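\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\CS}{\mathcal{C}\Sigma}
\newcommand{\Teich}{\mathcal{T}}
\newcommand{\Bers}{\mathcal{B}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\PML}{\mathcal{PML}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\ints}{\mathbb{Z}}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}

\begin{document}

\title[Optimal connectivity at infinity]{Optimal connectivity of the boundary of the curve graph and the dimension of convex cocompact limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Gabai proved that the Gromov boundary of the curve graph of a surface of complexity $\xi\geq 2$ is $(\xi-2)$-connected. We show that this is optimal for every surface: the homology of the boundary in degree $\xi-1$ has infinite rank. We also show that the limit set of a convex cocompact subgroup of the mapping class group has dimension at most $\xi-1$. Thus such a subgroup has virtual cohomological dimension at most $\xi$. Its domain of discontinuity is $(\xi-2)$-connected.
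\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $\Sigma=\Sigma_{g,n}$ be a connected oriented surface of genus $g$ with $n$ punctures. Throughout, its complexity $\xi=3g-3+n$ is at least $2$. We write $\CS$ for the curve graph and $\partial\CS$ for its Gromov boundary. By \cite{Klarreich}, this ``sphere at infinity'' is the space of ending laminations on $\Sigma$.

Gabai showed that $\partial\CS$ is $(\xi-2)$-connected and locally $(\xi-2)$-connected \cite{Gabai2}. Our first theorem says that neither statement can be improved for any surface.

\begin{theorem}\label{thm:optimal}
The singular homology group $H_{\xi-1}(\partial\CS;\ints)$ has infinite rank. Moreover, every nonempty open subset of $\partial\CS$ contains the image of a map from $S^{\xi-1}$ whose class in this group has infinite order. In particular, $\partial\CS$ is not $(\xi-1)$-connected, and it is not locally $(\xi-1)$-connected at any point.
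\end{theorem}

The $k$-dimensional N\"obeling space consists of the points of $\mathbb{R}^{2k+1}$ with at most $k$ rational coordinates. It is $(k-1)$-connected but not $k$-connected. So Theorem~\ref{thm:optimal} and Gabai's theorem give the following.

\begin{corollary}\label{cor:nobeling}
The homotopy type of $\partial\CS$ determines $\xi$. If $\partial\CS$ is homeomorphic to a N\"obeling space, then that space has dimension $\xi-1$.
\end{corollary}

We next prove the corresponding upper bound on dimension for limit sets. A subgroup $H$ of the mapping class group $\Mod(\Sigma)$ is \emph{convex cocompact} if it is finitely generated and an orbit map $H\to\CS$ is a quasi-isometric embedding.

\begin{theorem}\label{thm:dimension}
Let $H<\Mod(\Sigma)$ be convex cocompact. Then the virtual cohomological dimension of $H$ is at most $\xi$, and the limit set of $H$ in $\partial\CS$ has covering dimension at most $\xi-1$.
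\end{theorem}

\begin{corollary}\label{cor:bundles}
Let $E$ be a bundle over a closed aspherical manifold $B$ whose fiber is a closed oriented surface of genus $g\geq2$. If $\pi_1(E)$ is Gromov hyperbolic, then $\dim B\leq 3g-3$.
\end{corollary}

The same argument gives a connectivity result for the complement of the limit set in the sphere $\PML$ of projective measured laminations.

\begin{theorem}\label{thm:domain}
Let $H<\Mod(\Sigma)$ be convex cocompact, with limit set $\Lambda\subset\PML$. Then the domain of discontinuity $\PML-\Lambda$ is $(\xi-2)$-connected.
\end{theorem}

Theorems \ref{thm:dimension} and \ref{thm:domain} come from a statement about the complex structure of Teichm\"uller space $\Teich$. A complex manifold is \emph{strongly pseudoconvex} if it has a smooth proper function to $[0,\infty)$ which is strictly plurisubharmonic outside a compact set.

\begin{theorem}\label{thm:pseudoconvex}
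Let $H<\Mod(\Sigma)$ be convex cocompact and torsion free. Then $\Teich/H$ is strongly pseudoconvex.
\end{theorem}

We do not prove that all of $\partial\CS$ has dimension $\xi-1$; our upper bound uses the cocompact action of $H$ in an essential way. We also do not decide whether the bound in Theorem~\ref{thm:dimension} is attained.

\subsection{Previous results}

Wright proved that spheres in $\CS$ are connected when $\xi\geq4$, and that $\partial\CS$ is linearly connected \cite{Wright}. Heinonen, Klein-Seetharaman and Sun found the optimal connectivity statements for spheres when $\xi$ is $2$ or $3$ \cite{HKS}. Path connectivity of $\partial\CS$ is due to Gabai \cite{Gabai1}, following work of Leininger and Schleimer \cite{LS}. For higher connectivity the main result is the following.

\begin{theorem}[\cite{Gabai2}]\label{thm:gabai}
The space $\partial\CS$ is $(\xi-2)$-connected and locally $(\xi-2)$-connected. If $g=0$, it is the N\"obeling space of dimension $\xi-1$.
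\end{theorem}

Hensel and Przytycki had identified $\partial\CS$ with the N\"obeling curve when $\xi=2$, and they conjectured that $\partial\CS$ is always a N\"obeling space \cite{HP}. Theorem~\ref{thm:optimal} is thus already known in genus $0$, where Gabai detects essential spheres by their linking in $\PML$ with spheres in the curve complex.

In higher genus the curve complex suggests a different answer. For $g\geq1$ it has the homotopy type of a wedge of spheres, of dimension $2g-2$ if $n=0$ and $2g-3+n$ if $n>0$ \cite{Harer}. A duality between the curve complex and $\partial\CS$ inside $\PML$, of the kind conjectured at the end of \cite{Gabai2}, would place all the reduced homology of $\partial\CS$ in degree $4g-6$ or $4g-5+n$ respectively. Theorem~\ref{thm:optimal} shows that this fails whenever $g\geq3$, and also when $g=2$ and $n\geq1$.

For $g\geq 1$, the virtual cohomological dimension of $\Mod(\Sigma)$ is $4g-5$ if $n=0$ and $4g-4+n$ if $n>0$ \cite{Harer}. This bounds the virtual cohomological dimension of every subgroup. The upper bounds for the dimension of $\partial\CS$ in \cite{Gabai2,BB,HamenstadtEZ} also grow like $4g$. For convex cocompact subgroups, Theorem~\ref{thm:dimension} improves Harer's bound by $g-2$ for closed surfaces and by $g-1$ for punctured ones.

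\subsection{Organization of the proof}

All of the proofs use the Bers embedding of $\Teich$ in $\mathbb{C}^\xi$. We recall what we need about it in Section~\ref{sec:bers}.

In Section~\ref{sec:optimal} we base the embedding at a surface with a reflection symmetry. The reflection acts on $\mathbb{C}^\xi$ as a complex conjugation, and it fixes no ending lamination. Taking imaginary parts therefore gives an odd map $\partial\CS\to S^{\xi-1}$. Gabai's theorem gives an odd map in the other direction, and Borsuk's theorem says that the composition has odd degree.

In Section~\ref{sec:quotient} we prove Theorem~\ref{thm:pseudoconvex}. The length of a curve in a quasi-Fuchsian manifold is a pluriharmonic function on the Bers slice. We show that these functions separate the orbit of a compact set from all points far away from that orbit. The use of such functions to prove convexity properties of Bers slices goes back to Shiga \cite{Shiga}.

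In Section~\ref{sec:topology} we deduce Theorems \ref{thm:dimension} and \ref{thm:domain}. By work of Grauert and by Morse theory, the topology of $\Teich/H$ above the middle dimension is carried by a compact analytic subset. Diaz's theorem shows that this subset is too small to carry any. Our model here is the complex analysis of convex cocompact quotients of the unit ball; see \cite{Kapovich,DK}.

\subsection{Motivation}

One reason for studying connectivity in the curve graph, emphasized in \cite{Wright,CH}, is the question of Farb and Mosher about which groups are convex cocompact \cite{FM}. A convex cocompact fundamental group of a closed hyperbolic $d$-manifold gives an invariant $(d-1)$-sphere in $\partial\CS$, and a surface bundle with hyperbolic fundamental group. Kent and Leininger have constructed purely pseudo-Anosov surface subgroups, which they expect to be convex cocompact \cite{KLatoroidal}. Leininger and Schleimer embedded hyperbolic spaces of every dimension in curve graphs of suitable surfaces, and asked about equivariant versions \cite{LShyperbolic}. Theorem~\ref{thm:dimension} says that any equivariant version must have $d\leq\xi$.

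Our two main theorems single out the same dimension $\xi-1$. It is the first dimension in which $\partial\CS$ has an essential sphere, and no convex cocompact limit set exceeds it.

\section{Length functions on the Bers slice}\label{sec:bers}

A \emph{curve} is an essential, non-peripheral simple closed curve. Let $\ML$ be the space of compactly supported measured laminations, in which weighted curves are dense. For $Y\in\Teich$ we write $\ell_Y$ for hyperbolic length on $Y$. Thurston's compactification $\overline{\Teich}=\Teich\cup\PML$ is a closed ball with boundary $\PML$.

\begin{fact}[{\cite[Theorem 2.2]{Thurston}}]\label{fact:short}
Suppose $Y_j\in\Teich$ converge to $[\mu]\in\PML$. Then there are measured laminations $\mu_j\to\mu$ in $\ML$ with $\ell_{Y_j}(\mu_j)\to0$. By density, the $\mu_j$ may be taken to be weighted curves.
\end{fact}

Fix $X\in\Teich$ and write $X=\mathbb{H}/\Gamma$, where $\mathbb{H}$ is the upper half-plane. Let $Q\cong\mathbb{C}^\xi$ be the space of bounded holomorphic quadratic differentials for $\Gamma$ on the lower half-plane. Each $q\in Q$ is the Schwarzian derivative of a locally univalent map $w_q$. There is a representation $\rho_q:\Gamma\to\mathrm{PSL}_2(\mathbb{C})$, depending holomorphically on $q$, with
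\[
w_q\circ\gamma=\rho_q(\gamma)\circ w_q\qquad(\gamma\in\Gamma).
\]
The \emph{Bers slice} $\Bers\subset Q$ is the set of $q$ for which $w_q$ extends to a quasiconformal homeomorphism of the sphere conjugating $\Gamma$ to $\rho_q(\Gamma)$. It is a bounded domain, and $q\mapsto w_q(\mathbb{H})/\rho_q(\Gamma)$ is a biholomorphism $\Bers\to\Teich$. We identify $\Bers$ with $\Teich$. Thus $\Teich$ has a second compactification, the closure $\overline{\Bers}\subset Q$. The group $\Mod(\Sigma)$ acts on $\Teich$ by biholomorphisms; we never use an action of this group on $\overline{\Bers}$.

For $q\in\overline{\Bers}$ the representation $\rho_q$ is discrete and faithful. Given a curve $\alpha$, let $L_q(\alpha)$ be the translation length of $\rho_q(\alpha)$ on $\mathbb{H}^3$. Bers' inequality \cite{Bers} states that
\begin{equation}\label{eq:bers}
L_Y(\alpha)\leq 2\,\ell_Y(\alpha)\qquad\text{for all }Y\in\Teich.
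\end{equation}

\begin{theorem}[\cite{Brock1}, {\cite[Section 2]{Brock2}}]\label{thm:brock}
The function $L$ extends to a continuous function $\overline{\Bers}\times\ML\to[0,\infty)$ which is homogeneous in the second variable. Moreover:
\begin{enumerate}
\item If $Y\in\Teich$ and $\mu\neq0$, then $L_Y(\mu)>0$.
\item If $q\in\overline{\Bers}$ and $L_q(\mu)=L_q(\nu)=0$, then $i(\mu,\nu)=0$.
\end{enumerate}
\end{theorem}

The next statement is a consequence of the Ending Lamination Theorem.

\begin{theorem}[\cite{BCM}, {\cite[Section 6]{LS}}]\label{thm:elt}
For each ending lamination $\lambda$ there is exactly one point $b(\lambda)\in\overline{\Bers}$ such that $L_{b(\lambda)}$ vanishes on the measured laminations with support $\lambda$. The map $b:\partial\CS\to\overline{\Bers}$ is continuous and injective.
\end{theorem}

Finally we record a classical observation.

\begin{lemma}\label{lem:pluriharmonic}
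For every weighted curve $\mu$, the function $Y\mapsto L_Y(\mu)$ is pluriharmonic on $\Teich$.
\end{lemma}

\begin{proof}
It is enough to consider a curve $\alpha$. For $Y\in\Teich$ the element $\rho_Y(\alpha)$ is loxodromic. Its multiplier $k(Y)$ with $|k(Y)|>1$ is a holomorphic function of $Y$, and $L_Y(\alpha)=\log|k(Y)|$.
\end{proof}

\section{Connectivity of the boundary}\label{sec:optimal}

\subsection{Organization}

This section proves Theorem~\ref{thm:optimal}. We first find an involution acting freely on $\partial\CS$. We then construct an odd map to $S^{\xi-1}$, which detects one essential sphere. Pseudo-Anosov translates of this sphere give the rest of the theorem.

\subsection{Reflections}

Place the closed surface of genus $g$ in $\mathbb{R}^3$ so that it is invariant under reflection in a plane, and put the $n$ punctures on that plane. Uniformizing the induced conformal structure gives a hyperbolic surface $X$ with an orientation-reversing isometric involution $\phi$. Let $m$ be a component of the fixed set of $\phi$. It is a simple geodesic which is either closed or has both ends at punctures.

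In this section we base the Bers slice at this surface $X$. The involution $\phi$ acts on $\ML$, on $\CS$ and on $\partial\CS$ by homeomorphisms.

\begin{lemma}\label{lem:free}
The involution $\phi$ fixes no point of $\partial\CS$.
\end{lemma}

\begin{proof}
Suppose $\lambda$ is an ending lamination with $\phi(\lambda)=\lambda$, realized geodesically on $X$. The complementary regions of $\lambda$ are ideal polygons and once-punctured ideal polygons, so $\lambda$ crosses $m$ transversely. Every half-leaf is dense in $\lambda$. Hence some leaf $c:\mathbb{R}\to X$, parametrized by arclength, crosses $m$ at two times $t_0\neq t_1$.

The leaf $\phi(c)$ passes through $c(t_0)$, so it coincides with $c$. Near $c(t_0)$ the map $\phi$ is the reflection in $m$, and $c$ is transverse to $m$. Therefore $\phi(c(t))=c(2t_0-t)$ for all $t$. In the same way $\phi(c(t))=c(2t_1-t)$. So $c$ is periodic, which is impossible because $\lambda$ has no closed leaf.
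\end{proof}

\subsection{An odd map}

Normalize $\Gamma$ so that the imaginary axis is a lift of $m$. Then $\phi$ lifts to the reflection $r(z)=-\bar z$. This reflection normalizes $\Gamma$ and preserves both half-planes. Define
\[
\sigma:Q\to Q,\qquad (\sigma q)(z)=\overline{q(-\bar z)}.
\]
This is a complex antilinear involution, so its $(-1)$-eigenspace $Q^-$ has real dimension $\xi$.

\begin{lemma}\label{lem:equivariant}
For every $\lambda\in\partial\CS$ we have $b(\phi\lambda)=\sigma\, b(\lambda)$.
\end{lemma}

\begin{proof}
The map $r\circ w_q\circ r$ has Schwarzian derivative $\sigma q$. It extends to a quasiconformal conjugacy whenever $w_q$ does, so $\sigma$ preserves $\Bers$ and $\overline{\Bers}$. Up to conjugacy,
\[
\rho_{\sigma q}(\gamma)=r\,\rho_q(r\gamma r)\,r.
\]
Since $r$ extends to an isometry of $\mathbb{H}^3$, we get $L_{\sigma q}(\phi\alpha)=L_q(\alpha)$ for every curve $\alpha$ and every $q\in\overline{\Bers}$. By continuity the same holds for measured laminations. Thus $L_{\sigma b(\lambda)}$ vanishes on the measured laminations with support $\phi\lambda$. The uniqueness in Theorem~\ref{thm:elt} finishes the proof.
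\end{proof}

\begin{proposition}\label{prop:odd}
There is a continuous map $F:\partial\CS\to S^{\xi-1}$ such that $F(\phi\lambda)=-F(\lambda)$ for all $\lambda$.
\end{proposition}

\begin{proof}
The vector $b(\lambda)-\sigma b(\lambda)\in Q^-$ depends continuously on $\lambda$. By Lemma~\ref{lem:equivariant} it equals $b(\lambda)-b(\phi\lambda)$, so it changes sign when $\lambda$ is replaced by $\phi\lambda$. It is nonzero by Lemma~\ref{lem:free} and the injectivity of $b$. Let $F(\lambda)$ be its radial projection to the unit sphere of $Q^-$.
\end{proof}

\begin{proposition}\label{prop:sphere}
There is a continuous map $s:S^{\xi-1}\to\partial\CS$ such that $F\circ s$ has odd degree.
\end{proposition}

\begin{proof}
For $0\leq k\leq\xi-1$ we construct $s_k:S^k\to\partial\CS$ with $s_k(-x)=\phi\,s_k(x)$. Let $s_0$ send the two points of $S^0$ to any $\lambda$ and to $\phi\lambda$. Suppose $s_k$ is given and $k\leq\xi-2$. By Theorem~\ref{thm:gabai}, it extends over the upper hemisphere of $S^{k+1}$. The rule $s_{k+1}(-x)=\phi\,s_{k+1}(x)$ then defines $s_{k+1}$ on the lower hemisphere, and the two definitions agree on the equator.

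Let $s=s_{\xi-1}$. Then $F\circ s$ is an odd self-map of $S^{\xi-1}$, so it has odd degree by Borsuk's theorem.
\end{proof}

\subsection{Proving Theorem \ref{thm:optimal}}

We use three standard facts. The space $\partial\CS$ is not compact. The pairs formed by the attracting and repelling points of pseudo-Anosov maps are dense in $\partial\CS\times\partial\CS$. Finally, a pseudo-Anosov map acts on $\partial\CS$ with north--south dynamics.

\begin{proof}[Proof of Theorem \ref{thm:optimal}]
Let $\omega\in H^{\xi-1}(\partial\CS;\ints)$ be the pullback under $F$ of a generator, and let $s$ be as in Proposition~\ref{prop:sphere}. Then $d=\langle\omega,[s]\rangle$ is odd. Every point of $\partial\CS$ has a neighborhood on which $\omega$ vanishes, namely the preimage of an open hemisphere.

Let $U\subset\partial\CS$ be open and nonempty. The image $K$ of $s$ is compact, so its complement is open and nonempty. Choose a pseudo-Anosov map $h$ whose attracting point $\lambda^+$ lies in $U$ and whose repelling point $\lambda^-$ lies outside $K$. For large $k$, the map $h^k\circ s$ has image in $U$. Its class has infinite order, since $[s]$ does and $h^k$ is a homeomorphism. This proves the second statement.

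Now take $U=\partial\CS-K$, so that neither $\lambda^+$ nor $\lambda^-$ lies in $K$. Choose neighborhoods $U^\pm$ of $\lambda^\pm$ on which $\omega$ vanishes. After replacing $h$ by a power, we have $h^k(K)\subset U^+$ and $h^{-k}(K)\subset U^-$ for all $k\geq1$. Therefore
\[
\big\langle (h^{-j})^*\omega,\ [h^k\circ s]\big\rangle=\big\langle\omega,\ [h^{k-j}\circ s]\big\rangle
=\begin{cases} d&\text{if }j=k,\\ 0&\text{if }j\neq k.\end{cases}
\]
So the classes $[h^k\circ s]$, for $k\in\ints$, are linearly independent.
\end{proof}

\begin{remark}
The argument also limits the connectivity of natural subsets of $\PML$. Let $W\subset\PML$ be $\phi$-invariant and consist of laminations whose supports are ending laminations. If $W$ were $(\xi-1)$-connected, the construction in Proposition~\ref{prop:sphere} would give an equivariant map $S^\xi\to W$. Forgetting measures and applying $F$ would give an odd map $S^\xi\to S^{\xi-1}$, contrary to the Borsuk--Ulam theorem. In particular, the sets of filling uniquely ergodic laminations and of cobounded laminations studied in \cite{CH} are not $(\xi-1)$-connected.
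\end{remark}

\section{Quotients of Teichm\"uller space}\label{sec:quotient}

In this section $H<\Mod(\Sigma)$ is convex cocompact and torsion free, and the Bers slice is based at an arbitrary point $X\in\Teich$.

\subsection{Organization}

This section proves Theorem~\ref{thm:pseudoconvex}. We first locate the points of $\overline{\Bers}$ at which orbits of $H$ accumulate. The main lemma then separates these points from the far part of a fundamental set, using a single length function at a time. We finish by summing the resulting functions over $H$.

\subsection{Definitions}

Let $\Lambda\subset\PML$ be the set of accumulation points of $H\cdot X$ in $\overline{\Teich}$. It is compact, and it is empty if $H$ is trivial. Our definition of convex cocompactness agrees with that of Farb and Mosher by \cite{KLshadows,HamenstadtCC}. We use the following consequences.

\begin{theorem}[\cite{FM,KLshadows}]\label{thm:cc}
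The group $H$ is Gromov hyperbolic, and:
\begin{enumerate}
\item every point of $\Lambda$ is filling and uniquely ergodic;
\item $H$ acts properly discontinuously and cocompactly on $\overline{\Teich}-\Lambda$.
\end{enumerate}
\end{theorem}

By part (1), if $[\lambda]\in\Lambda$ and $[\mu]\in\PML-\Lambda$, then $i(\lambda,\mu)>0$. By part (2), we may fix a compact set $D\subset\overline{\Teich}-\Lambda$ whose $H$-translates cover $\overline{\Teich}-\Lambda$.

\begin{definition}
Let
\[
Z=\{q\in\overline{\Bers}: L_q(\lambda)=0\text{ for some }[\lambda]\in\Lambda\}.
\]
For a nonempty compact set $K\subset\Teich$, let $C(K)=(H\cdot K)\cup Z\subset\overline{\Bers}$.
\end{definition}

The set $Z$ is compact, since $\Lambda$ is compact and $L$ is continuous.

\begin{lemma}\label{lem:accumulate}
Let $K\subset\Teich$ be compact, let $Y_j\in K$, and let $h_j\in H$ be distinct. Then every accumulation point of $h_jY_j$ in $\overline{\Bers}$ lies in $Z$. Consequently $C(K)$ is compact.
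\end{lemma}

\begin{proof}
Pass to a subsequence so that $h_jY_j\to q$ in $\overline{\Bers}$ and $h_jX\to[\lambda]\in\Lambda$ in $\overline{\Teich}$. Fact~\ref{fact:short} gives weighted curves $\lambda_j\to\lambda$ with $\ell_{h_jX}(\lambda_j)\to0$.

The Teichm\"uller distance from $h_jX$ to $h_jY_j$ equals that from $X$ to $Y_j$, so it is bounded by some $R$. By \eqref{eq:bers} and Wolpert's inequality,
\[
L_{h_jY_j}(\lambda_j)\leq2\,\ell_{h_jY_j}(\lambda_j)\leq 2e^{2R}\,\ell_{h_jX}(\lambda_j)\longrightarrow0.
\]
Theorem~\ref{thm:brock} now gives $L_q(\lambda)=0$, so $q\in Z$. The last statement follows because $Z$ and each translate of $K$ are compact.
\end{proof}

\subsection{Main lemma}

\begin{lemma}\label{lem:main}
For every nonempty compact set $K\subset\Teich$ there is a compact set $K'\subset\Teich$ with the following property. For each $Y\in(D\cap\Teich)-K'$ there is a weighted curve $\mu$ such that
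\begin{equation}\label{eq:separate}
L_Y(\mu)<\min_{q\in C(K)}L_q(\mu).
\end{equation}
\end{lemma}

\begin{proof}
Suppose not. Then there are points $Y_j\in D\cap\Teich$ which leave every compact subset of $\Teich$, and for which \eqref{eq:separate} fails for all weighted curves. Since $D$ is compact, we may assume that $Y_j\to[\nu]\in\PML-\Lambda$.

We claim that $L_q(\nu)>0$ for every $q\in C(K)$. For $q\in H\cdot K$ this is Theorem~\ref{thm:brock}(1). If $q\in Z$, then $L_q(\lambda)=0$ for some $[\lambda]\in\Lambda$. As $i(\lambda,\nu)>0$, the claim follows from Theorem~\ref{thm:brock}(2).

By Lemma~\ref{lem:accumulate} the set $C(K)$ is compact. So there are a number $\delta>0$ and a neighborhood $V$ of $\nu$ in $\ML$ such that $L\geq\delta$ on $C(K)\times V$. Fact~\ref{fact:short} gives weighted curves $\nu_j\to\nu$ with $\ell_{Y_j}(\nu_j)\to0$. For large $j$ we have $\nu_j\in V$, and $L_{Y_j}(\nu_j)<\delta$ by \eqref{eq:bers}. Thus \eqref{eq:separate} holds for $Y_j$ and $\nu_j$, a contradiction.
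\end{proof}

\begin{corollary}\label{cor:peak}
Let $K$ and $K'$ be as in Lemma~\ref{lem:main}, let $Y\in(D\cap\Teich)-K'$, and let $t>0$. There is a continuous function $f:\overline{\Bers}\to\mathbb{R}$ such that:
\begin{enumerate}
\item $f$ is smooth and strictly plurisubharmonic on $\Teich$;
\item $f<0$ on $C(K)$, and $f(Y)>t$;
\item for every compact $J\subset\Teich$, we have $f<0$ on $hJ$ for all but finitely many $h\in H$.
\end{enumerate}
\end{corollary}

\begin{proof}
Take $\mu$ as in Lemma~\ref{lem:main}, and a number $c$ strictly between the two sides of \eqref{eq:separate}. Fix a Hermitian norm on $Q$ and put
\[
f(q)=N\big(c-L_q(\mu)\big)+\|q\|^2.
\]
Property (1) follows from Lemma~\ref{lem:pluriharmonic}. Since $\|q\|^2$ is bounded on $\overline{\Bers}$, property (2) holds when $N$ is large.

The set $\{f\geq0\}\subset\overline{\Bers}$ is compact, and by (2) it is disjoint from $Z$. By Lemma~\ref{lem:accumulate} it meets $hJ$ for only finitely many $h\in H$. This is property (3).
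\end{proof}

\subsection{Proving Theorem \ref{thm:pseudoconvex}}

\begin{proof}[Proof of Theorem \ref{thm:pseudoconvex}]
Choose nonempty compact sets $K_0,K_1,\dots$ with union $\Teich$, such that the interior of $K_{k+1}$ contains both $K_k$ and the set $K_k'$ from Lemma~\ref{lem:main}. For $k\geq0$ the set
\[
E_k=(D\cap K_{k+2})-\operatorname{int}K_{k+1}
\]
is compact and disjoint from $K_k'$. By Corollary~\ref{cor:peak} and compactness, there is a finite family $\mathcal{F}_k$ of functions satisfying (1) and (3) of that corollary, such that every member of $\mathcal{F}_k$ is negative on $C(K_k)$, and at each point of $E_k$ some member exceeds $k+1$.

Let $\chi:\mathbb{R}\to[0,\infty)$ be smooth and convex, with $\chi=0$ on $(-\infty,0]$ and $\chi'>0$ on $(0,\infty)$. Define
\[
u(Y)=\sum_{k\geq0}\ \sum_{f\in\mathcal{F}_k}\ \sum_{h\in H}\chi\big(f(hY)\big),\qquad Y\in\Teich.
\]

We first check that the sum is locally finite. A compact set $J\subset\Teich$ lies in some $K_j$. If $k\geq j$, then $hJ\subset C(K_k)$ for every $h\in H$, so all terms with index $k$ vanish on $J$. This leaves finitely many functions $f$. By property (3), each of them contributes on $J$ for only finitely many $h$.

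Hence $u$ is smooth and $H$-invariant. Each term is plurisubharmonic, because $H$ acts by biholomorphisms. A term is strictly plurisubharmonic wherever it is positive. So $u$ is strictly plurisubharmonic on $\{u>0\}$.

Finally, suppose $Y\notin H\cdot K_{j+1}$. Some translate of $Y$ lies in $D\cap\Teich$. This translate is outside $K_{j+1}$, so it belongs to $E_k$ for some $k\geq j$. It follows that $u(Y)\geq\chi(j+1)$. These numbers are positive and tend to infinity with $j$.

Since $H$ is torsion free, it acts freely on $\Teich$, and $\Teich/H$ is a complex manifold. We have shown that $u$ descends to a proper function on it which is strictly plurisubharmonic outside the image of $K_1$.
\end{proof}

\section{Dimension and connectivity for limit sets}\label{sec:topology}

\subsection{Organization}

This section proves Theorems \ref{thm:dimension} and \ref{thm:domain} and Corollary~\ref{cor:bundles}. The group $\Mod(\Sigma)$ is virtually torsion free, and passing to a subgroup of finite index does not change limit sets. So we continue to assume that $H$ is torsion free. We write $M=\Teich/H$, and we regard the function $u$ constructed above as a function on $M$.

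We first bound the dimension of the compact analytic subsets of $M$. We then replace $u$ by a function which is strictly plurisubharmonic away from those subsets, and apply Morse theory.

\subsection{The compact analytic subset}

We apply the solution of the Levi problem to $M$.

\begin{theorem}[\cite{Grauert,Narasimhan}]\label{thm:grauert}
Let $M$ be a strongly pseudoconvex complex manifold. There are a Stein space $M'$, a proper holomorphic surjection $\pi:M\to M'$ and a finite set $P\subset M'$ such that $\pi$ is biholomorphic over $M'-P$, and the compact analytic set $A=\pi^{-1}(P)$ has no isolated points.
\end{theorem}

We keep the notation $\pi$, $P$ and $A$. The set $A$ may be empty, in which case $M$ is Stein.

\begin{lemma}\label{lem:diaz}
The real dimension of $A$ is less than $\xi$.
\end{lemma}

\begin{proof}
The map from $M$ to the moduli space $\Teich/\Mod(\Sigma)$ is holomorphic and has discrete fibers. By Remmert's proper mapping theorem and Chow's theorem, the image of $A$ is a complete subvariety of the same dimension as $A$. Labelling the punctures gives a complete subvariety of $\mathcal{M}_{g,n}$ of this dimension. So it suffices to bound the complex dimension $a$ of such a subvariety.

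For $g\geq2$ and $n=0$, Diaz's theorem says that $a\leq g-2$ \cite{Diaz}. Hence $2a<3g-3$.

Suppose $g\geq1$ and $n\geq1$. The fibers of the forgetful map $\mathcal{M}_{g,n}\to\mathcal{M}_{g,1}$ are finite quotients of configuration spaces of an affine curve, so they contain no complete curves. Thus $a$ is at most the largest dimension of a complete subvariety of $\mathcal{M}_{g,1}$. This is $0$ if $g=1$. If $g\geq2$ it is at most $g-1$, by Diaz's theorem, since $\mathcal{M}_{g,1}\to\mathcal{M}_g$ has one-dimensional fibers. In both cases $2a\leq 2g-2<\xi$.

Lastly, $\mathcal{M}_{0,n}$ is affine, so $a=0$ when $g=0$.
\end{proof}

\subsection{A Morse function}

\begin{lemma}\label{lem:psi}
There is a smooth proper function $\psi:M\to[0,\infty)$ such that $\psi^{-1}(0)=A$ and $\psi$ is strictly plurisubharmonic on $M-A$.
\end{lemma}

\begin{proof}
Let $x\in M-A$. By Cartan's Theorem B, there are holomorphic functions on $M'$ which vanish on $P$ and have any prescribed $1$-jet at the smooth point $\pi(x)$. Pulling such functions back, we obtain countably many holomorphic functions $g_i$ on $M$ with the following properties. They all vanish on $A$. At each point of $M-A$, one of them is nonzero and their differentials span the cotangent space.

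Choose $c$ with $u<c$ on $A$, and let
\[
\psi=\chi(u-c)+\sum_i\varepsilon_i|g_i|^2.
\]
Here the $\varepsilon_i>0$ are so small that the series converges, with all of its derivatives, uniformly on compact sets. The first term is proper and plurisubharmonic, and it vanishes on $A$. The second vanishes exactly on $A$ and is strictly plurisubharmonic elsewhere.
\end{proof}

Strict plurisubharmonicity is an open condition on $2$-jets. So away from any neighborhood of $A$ we may perturb $\psi$ to a Morse function with the same properties. A critical point of a strictly plurisubharmonic Morse function has index at most the complex dimension, which here is $\xi$. This is the observation of Andreotti and Frankel \cite{AF}. It has two consequences.

\begin{fact}\label{fact:morse}
Let $0<\varepsilon<c$ be regular values of $\psi$. Up to homotopy equivalence:
\begin{enumerate}
\item $M$ is obtained from $\{\psi\leq\varepsilon\}$ by attaching cells of dimension at most $\xi$;
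\item $\{\psi\geq\varepsilon\}$ is obtained from $\{\psi\geq c\}$ by attaching cells of dimension at least $\xi$.
\end{enumerate}
\end{fact}

For the second statement one uses $-\psi$, whose critical points have index at least $2\xi-\xi$.

\subsection{Proving Theorem \ref{thm:dimension}}

\begin{proof}[Proof of Theorem \ref{thm:dimension}]
The analytic set $A$ is a subcomplex of a triangulation of $M$, so it is a deformation retract of a neighborhood $W$. Since $\psi$ is proper and vanishes only on $A$, there is a regular value $\varepsilon>0$ with $\{\psi\leq\varepsilon\}\subset W$.

Let $V$ be any $\ints H$-module, viewed as a local system on $M$, and let $j>\xi$. By Fact~\ref{fact:morse}(1), the restriction map
\[
H^j(M;V)\longrightarrow H^j(\{\psi\leq\varepsilon\};V)
\]
is injective. It factors through $H^j(W;V)\cong H^j(A;V)$, which is zero by Lemma~\ref{lem:diaz}. Therefore $H^j(M;V)=0$. As $\Teich$ is contractible, $M$ is a $K(H,1)$, and so $H$ has cohomological dimension at most $\xi$.

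The orbit map $H\to\CS$ is a quasi-isometric embedding, so the limit set of $H$ in $\partial\CS$ is homeomorphic to the Gromov boundary $\partial H$. By the theorem of Bestvina and Mess \cite{BM}, the dimension of $\partial H$ is one less than the cohomological dimension of $H$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:bundles}]
After passing to a double cover of $B$, we may assume that the monodromy preserves the orientation of the fiber. Since $B$ is aspherical, $\pi_1(E)$ is an extension of $\pi_1(B)$ by the fundamental group of the fiber. By \cite[Theorem 1.2]{FM}, the monodromy has finite kernel and convex cocompact image. The group $\pi_1(B)$ is torsion free, so the kernel is trivial. Its cohomological dimension is $\dim B$, and Theorem~\ref{thm:dimension} applies.
\end{proof}

\subsection{Proving Theorem \ref{thm:domain}}

Recall that a pair $(U,U')$ is \emph{$k$-connected} if, for all $j\leq k$, every map $(D^j,\partial D^j)\to(U,U')$ is homotopic rel boundary to a map into $U'$.

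\begin{lemma}\label{lem:lefschetz}
For each regular value $c>0$ of $\psi$, the pair $(M,\{\psi\geq c\})$ is $(\xi-1)$-connected.
\end{lemma}

\begin{proof}
Consider a map $(D^j,\partial D^j)\to(M,\{\psi\geq c\})$ with $j\leq\xi-1$. By Lemma~\ref{lem:diaz}, the polyhedron $A$ has real codimension greater than $\xi$. So a small homotopy rel boundary makes the image disjoint from $A$. The image then lies in $\{\psi\geq\varepsilon\}$ for some regular value $\varepsilon\in(0,c)$. Now apply Fact~\ref{fact:morse}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:domain}]
By Theorem~\ref{thm:cc}(2), the quotient $\overline{M}=(\overline{\Teich}-\Lambda)/H$ is a compact topological manifold with interior $M$ and boundary $(\PML-\Lambda)/H$. Let $C\cong\partial\overline{M}\times[0,1)$ be an open collar of the boundary. Its complement is a compact subset of $M$, so there is a regular value $c>0$ with $\{\psi\geq c\}\subset C$.

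Consider a map $(D^j,\partial D^j)\to(\overline{M},C)$ with $j\leq\xi-1$. The set $\{\psi\leq c\}$ is also compact in $M$. So by sliding along the collar we can homotope the map, as a map of pairs, to a map into $(M,\{\psi\geq c\})$. By Lemma~\ref{lem:lefschetz}, it can then be homotoped into $C$. Since $C$ deformation retracts to $\partial\overline{M}$, the pair $(\overline{M},\partial\overline{M})$ is $(\xi-1)$-connected.

Lifting homotopies shows that the covering pair $(\overline{\Teich}-\Lambda,\ \PML-\Lambda)$ is also $(\xi-1)$-connected. The space $\overline{\Teich}-\Lambda$ is a closed ball with part of its boundary removed, so it is contractible. It follows that $\PML-\Lambda$ is $(\xi-2)$-connected.
\end{proof}

\end{document}
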